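\documentclass{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\Exp}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eee}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Free}{\mathcal{F}}
\newcommand{\Mod}{\mathcal{M}}
\newcommand{\Good}{\mathcal{G}}
\newcommand{\TV}{\mathrm{TV}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Glassy Slowdown in the High-Dimensional Hard Sphere Model\\ via Nearly Conserved Observables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Metropolis algorithm for hard spheres in high dimension $d$ is slow at densities of order $d\,2^{-d}$, the scale predicted by the mean-field theory of glasses. At density $\varphi\, d\, 2^{-d}$, for any fixed $\varphi$ above an absolute constant, every single-particle Metropolis chain needs $\exp(\Omega(\sqrt d))$ sweeps to forget a typical equilibrium configuration, whatever its step distribution. The result is for the ordinary model on a flat torus, and it does not assume that the equilibrium state is a liquid. The proof is a dichotomy. Either the configuration carries a spatial modulation that survives for exponential time, or almost all of its spheres are trapped in cages of radius $O(1/(\varphi\sqrt d))$ diameters.
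\end{abstract}

\section{Introduction}

The Metropolis algorithm was invented in order to sample random packings of hard disks~\cite{metropolis}. It repeatedly picks a particle, proposes a random displacement, and accepts the proposal if it creates no overlap. A basic question about it, in any dimension $d$, is at what density it stops being efficient.

Rigorous work has approached this question from below. Kannan, Mahoney and Montenegro~\cite{KMM} proved rapid mixing with global moves up to density $2^{-(d+1)}$, and Hayes and Moore~\cite{HM} raised the planar bound from $1/8$ to $0.154$. In high dimension, later bounds on the gaseous phase~\cite{HPP,MP} remained of order $2^{-d}$ until G\"obel, Jenssen, Michelen, Pappik, Perkins and Schiller~\cite{GJMPPS} reached order $d\,2^{-d}$.

Physicists predict that local dynamics fails at this same order. According to mean-field theory~\cite{KW,PZ,MKZ}, the liquid turns into a glass at density about $4.8\,d\,2^{-d}$, above which each sphere is confined by its neighbors to a small cage. To our knowledge, no slowdown of the equilibrium dynamics with small steps has been proved at this scale. The main obstacle is that we do not know what the equilibrium state is. If some packings are exponentially denser than those now known, as conjectured in~\cite{TS}, then at density $C d\,2^{-d}$ with $C$ large the system need not be a liquid at all.

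In this paper we prove the predicted slowdown, with a large constant in place of $4.8$. We avoid identifying the equilibrium state by showing that any departure from the liquid structure is itself very slow to relax.

\section{Preliminaries}

\subsection{Configurations of Hard Spheres}

We take spheres of diameter $1$ in the torus $\T=(\R/L\mathbb{Z})^d$, which has volume $V=L^d$. Let $B(x,r)$ be the open ball of radius $r$ about $x$, and let $v$ be the volume of a ball of radius $1$. A \emph{configuration} is a tuple $X=(x_1,\dots,x_n)\in\T^n$ with $|x_i-x_j|\ge1$ for $i\neq j$. We write $\Omega$ for the set of configurations and $\mu$ for the uniform distribution on it. The density is $\rho=nv2^{-d}/V$, and we parametrize it by
\[
\rho=\varphi\, d\,2^{-d},\qquad K=\frac{nv}{V}=\varphi\, d .
\]
Thus $K$ is the mean number of centers in a ball of radius $1$.

We assume throughout that $\Omega$ has positive volume. At the densities we consider, this is automatic for $L\ge d$: restrict a suitable translate of a packing of density $(\frac12-o(1))\,d\log d\;2^{-d}$~\cite{CJMS} to a cube of side $L-2$.

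\subsection{Single-Particle Dynamics}

Let $\nu$ be any probability measure on $\T$ that is symmetric under $\xi\mapsto-\xi$. A step of the \emph{Metropolis chain with step distribution $\nu$} chooses $i$ uniformly and $\xi\sim\nu$, and replaces $x_i$ by $x_i+\xi$ if the result is in $\Omega$. Its transition kernel $P$ is reversible with respect to $\mu$. A \emph{sweep} is $n$ steps.

When $\nu$ is uniform on $\T$, this is the global-move chain of~\cite{KMM,HM}. When $\nu$ is supported near the origin, it is the local algorithm used in simulations. At densities of order $d\,2^{-d}$ one expects long steps to be rejected almost always. The interesting case is that of short steps, which are accepted at a constant rate.

For comparison, we recall the result of~\cite[Section 1]{GJMPPS}. It concerns the grand canonical ensemble, where the number of spheres is controlled by an activity.

\begin{theorem}[\cite{GJMPPS}]
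For activities up to $(\eee/2+o(1))^{d/2}/v$, the hard sphere model has a unique infinite-volume Gibbs measure, and heat-bath dynamics with large enough blocks mixes in $O(V\log V)$ steps in a box of volume $V$. These activities reach densities of order $d\,2^{-d}$.
\end{theorem}

\section{Related Work}

The mean-field theory of hard spheres rests on the assumption that the liquid is locally tree-like in high dimension~\cite{FP}. From there, replica calculations~\cite{PZ} and dynamical calculations~\cite{MKZ} give the threshold $\varphi\approx4.8$. Mode-coupling theory instead puts the transition at order $d^2\,2^{-d}$~\cite{SS}. Simplified models build in the required independence, either by shifting each pair interaction at random~\cite{MK} or by replacing all spheres but one with fixed Poisson obstacles; see~\cite{CM} for recent work on the latter. Rigorous results on clustering, such as~\cite{AC}, likewise rely on a random instance. Our model has no such randomness, so the tree structure has to be derived.

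Worst-case slowness is a different matter. Local chains can be stuck in jammed configurations of arbitrarily low density~\cite{kahle}, but this says nothing about typical configurations. All of our statements concern initial states drawn from $\mu$.

We borrow several ideas. Labelling a cage by a nearby minimum of a soft energy goes back to the inherent structures of Stillinger and Weber~\cite{SW}, and we analyze it by the cavity method. The fact that exclusion balls overlap very little in high dimension drives the packing bounds of~\cite{JJP,CJMS}. We also use Ball's Markov type inequality~\cite{ball}, the sumset inequality of Macbeath and Kneser~\cite{kneser}, and Stein's method for Poisson processes~\cite{BB}.

\section{Main Result}

Below, $o(1)$ denotes a quantity that tends to zero as $d\to\infty$, uniformly in all other parameters.

\begin{theorem}\label{thm:main}
There is an absolute constant $C_0$ with the following property. Suppose that $10\le L\le 2^d$ and $C_0\le\varphi\le\frac1{800}\log d$. Then for every step distribution $\nu$ and every
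\[
t\le n\exp\big(\eee^{-200\varphi}\sqrt d\,\big),
\]
we have
\[
\int_\Omega \big\|P^t(X,\cdot)-\mu\big\|_{\TV}\dd\mu(X)=1-o(1).
\]
This remains true if the labels of the spheres are ignored.
\end{theorem}

\noindent
The number of sweeps is $\exp(\Omega(\sqrt d))$ for fixed $\varphi$, and is at least $\exp(d^{1/4})$ over the whole range. Like the mean-field prediction, this is a statement about how the relaxation time grows with $d$. It does not assert a phase transition in a fixed dimension.

Theorem~\ref{thm:main} follows from a more informative statement. In Section~\ref{sec:mod} we define a translation-invariant set $\Mod\subseteq\Omega$ of \emph{modulated} configurations. Roughly, these are the configurations in which the space available to an extra sphere is unevenly distributed over the torus. Let $X_t=(x_1(t),\dots,x_n(t))$ be the chain started from $X_0\sim\mu$.

\begin{theorem}\label{thm:dichotomy}
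Under the same assumptions on $L$ and $\varphi$, the following hold for every $\nu$.
\begin{itemize}
\item[(a)] For $t\le n\exp(\eee^{-200\varphi}d)$,
\[
\int_{\Mod}\Big(1-\big\|P^t(X,\cdot)-\mu\big\|_{\TV}\Big)\dd\mu(X)=o(1),
\]
even if labels are ignored.
\item[(b)] For $t\le n\exp(\eee^{-200\varphi}\sqrt d)$,
\[
\Prob\Big[X_0\notin\Mod\ \text{ and }\ |x_1(t)-x_1(0)|>\frac{C_0}{\varphi\sqrt d}\Big]=o(1).
\]
\end{itemize}
\end{theorem}

The proof uses two observables that the chain nearly conserves. The first estimates the center of each sphere's cage, by inflating the spheres slightly and relaxing the overlaps. On a Poisson tree it is almost unaffected by a short move (Section~\ref{sec:tree}). The second points to the places where the free volume is anomalous. It changes slowly because no single sphere has much influence on it, and this gives part~(a) (Section~\ref{sec:mod}). When there are no such places, the free volume is equidistributed (Section~\ref{sec:free}). Since each sphere is uniform in the free volume left by the others, its neighborhood is then a Poisson tree (Section~\ref{sec:nbhd}), and part~(b) follows (Section~\ref{sec:end}).

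\subsection{Nearly Conserved Observables}

We pass from one step to many by the following inequality~\cite{ball}.

\begin{lemma}\label{lem:type}
For every bounded measurable map $\Phi$ from $\Omega$ to a separable Hilbert space,
\[
\Exp\|\Phi(X_t)-\Phi(X_0)\|^2\le t\;\Exp\|\Phi(X_1)-\Phi(X_0)\|^2 .
\]
\end{lemma}

\begin{proof}
The left side is $2\langle\Phi,(I-P^t)\Phi\rangle$. The operator $P$ is self-adjoint, and $1-s^t\le t(1-s)$ for $s\in[-1,1]$.
\end{proof}

From now on $d$ is large, and $C,c$ denote positive absolute constants that may change from line to line. We fix
\begin{gather*}
R=1+d^{-1/2},\qquad r_*=\eee^{-40\varphi},\qquad \gamma=r_*^4/64,\qquad b=\eee^{\gamma d/40},\\
D=\lceil \eee^{2\sqrt d}\,\rceil,\qquad \ell=\Big\lfloor\frac{\log b}{2000\sqrt d}\Big\rfloor,\qquad k=D^{5\ell}.
\end{gather*}
Our errors will be negative powers of $b$. The numbers $D$, $\ell$ and $k$ govern the degree, depth and size of the neighborhoods that we explore. The assumptions on $\varphi$ and $L$ give
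\[
\log b\ge d^{3/4},\qquad \ell\ge d^{1/4},\qquad k\le b^{1/100},\qquad 0.9^d\le b^{-2},\qquad b^{10}\le n\le \eee^{d^2}.
\]
In particular, powers of $d$ and the factor $R^d\le\eee^{\sqrt d}$ are $b^{o(1)}$. We write $\Gamma(X)$ for the graph that joins two centers of $X$ when their distance is less than $R$.

\subsection{Cages on a Poisson Tree}\label{sec:tree}

Let $\alpha$ be a large absolute constant, and put
\[
\delta=\alpha/\varphi,\qquad a=\delta/1000 .
\]
In this subsection the constants $C,c$ do not depend on $\alpha$. We first choose $\alpha$ large, and then $C_0\ge\alpha$ large enough that $\delta$ is small. Fix a nonincreasing, $1$-Lipschitz, continuously differentiable ``force'' $F:\R\to[0,2\delta]$ with $F=0$ on $[\delta,\infty)$ and $F'=-1$ on $[-\delta/2,\delta/2]$.

Consider a locally finite graph whose edges carry vectors $x_{ij}=-x_{ji}$ with $1\le|x_{ij}|<R$. In $\Gamma(X)$ these are $x_{ij}=x_j-x_i$. If each vertex $i$ is displaced by $u_i/d$, the edge vectors and their rescaled \emph{gaps} become
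\[
x_{ij}(u)=x_{ij}+\frac{u_j-u_i}{d},\qquad
h_{ij}(u)=\frac d2\big(|x_{ij}(u)|^2-1\big)=h_{ij}(0)+x_{ij}\cdot(u_j-u_i)+\frac{|u_j-u_i|^2}{2d}.
\]
The energy $U(u)=\sum_{\{i,j\}}\int_{h_{ij}(u)}^\infty F$ has gradient $\nabla_iU=\sum_jF(h_{ij}(u))\,x_{ij}(u)$. Its Hessian is the quadratic form
\begin{equation}\label{eq:hess}
Q_u(e)=\sum_{\{i,j\}}\Big(|F'(h_{ij}(u))|\,\big(x_{ij}(u)\cdot(e_j-e_i)\big)^2-\frac{F(h_{ij}(u))}{d}\,|e_j-e_i|^2\Big).
\end{equation}
The \emph{descent} starts from $u=0$ and updates all vertices in parallel by
\[
u_i\leftarrow\Pi\big(u_i-\eta\nabla_iU(u)\big).
\]
Here $\Pi$ is the nearest-point projection onto the ball $|u_i|\le2a\sqrt d$, and $\eta$ is a small constant multiple of $1/\alpha$, fixed below. After $s$ steps, $u_i$ depends only on the vertices within graph distance $s$ of $i$. We define the \emph{cage center} $Z_i(X)=x_i+u_i/d$, where $u$ is the result of $\ell$ steps on $\Gamma(X)$. Thus
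\begin{equation}\label{eq:close}
|Z_i(X)-x_i|\le 2a/\sqrt d .
\end{equation}

In the \emph{Poisson tree}, the vectors from each vertex to its children form an independent Poisson process of intensity $n/V$ on the shell $1\le|x|<R$. Their gaps have intensity $K(1+2h/d)^{d/2-1}$, which lies between $K$ and $K\eee^h$. Note that $K\delta=\alpha d$.

In any rooted tree, let $T_j$ be the subtree formed by $j$ and its descendants. Let $y_j^{s}$ be the value of $u_j$ after $s$ steps of the descent on $T_j$ alone. Given a vertex $i$ and a time $s$, we abbreviate $x_j=x_{ij}$, $h_j=h_{ij}(0)$ and $y_j=y_j^s$ for the children $j$ of $i$. We call $(i,s)$ \emph{good} if the following hold, with sums running over these children.
\begin{itemize}
\item[(G1)] For all $w,w'\in\R^d$ of norm at most $\delta\sqrt d$,
\[
\sum_j\big(|x_j\cdot w|+|x_j\cdot w'|+|x_j\cdot y_j|+3\delta-h_j\big)_+^2\le C_1\alpha d\,\delta^2 .
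\]
\item[(G2)] For all $|w|\le a\sqrt d$ and all unit vectors $e$, at least $\alpha d/10$ children satisfy
\[
h_j\le\delta/4,\qquad |x_j\cdot w|+|x_j\cdot y_j|\le\delta/8,\qquad |x_j\cdot e|\ge 1/(10\sqrt d).
\]
\item[(G3)] $\big|\sum_jF\big(h_j+x_j\cdot y_j+|y_j|^2/2d\big)\,x_j\big|\le C_2\,\delta\sqrt{\alpha d}$.
\end{itemize}

\begin{lemma}\label{lem:good}
For suitable absolute constants $C_1,C_2$, independent of $\alpha$, and for each $s$, the pair $(\mathrm{root},s)$ in the Poisson tree is good with probability at least $1-4\eee^{-d}$.
\end{lemma}

\begin{proof}
The $y_j$ are i.i.d., independent of the $x_j$, rotation invariant, and of norm at most $2a\sqrt d$. We use standard facts about nets, uniform vectors on the sphere and VC classes~\cite{vershynin}.

For (G1), first fix $w,w'$ of norm at most $2\delta\sqrt d$. Given $h_j$, the variable $A=3+(|x_j\cdot w|+|x_j\cdot w'|+|x_j\cdot y_j|)/\delta$ is stochastically dominated by a fixed subgaussian variable $A_0$. Let $\Sigma$ be the sum in (G1). The exponential formula for Poisson processes gives, for small $c$,
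\[
\log\Exp\,\eee^{c\Sigma/\delta^2}\le\int_0^\infty K\eee^h\,\Exp\big[\eee^{c(A_0-h/\delta)_+^2}-1\big]\dd h\le K\delta\,\Exp\big[A_0\,\eee^{\delta A_0+cA_0^2}\big]\le C\alpha d .
\]
So $\Sigma\le C_1\alpha d\delta^2$ except with probability $\eee^{-5d}$. The ball of radius $\delta\sqrt d$ lies in the convex hull of $5^d$ points of norm $2\delta\sqrt d$, and $\Sigma$ is convex in $(w,w')$. A union bound over $25^d$ pairs proves (G1), except with probability $\eee^{-d}$.

For (G2), the number $m$ of children with $h_j\le\delta/4$ is Poisson with mean at least $\alpha d/4$. Hence $m\ge\alpha d/5$ except with probability $\eee^{-d}$. Given $m$, these children are i.i.d. For fixed $w$ and $e$, the second condition fails with probability at most $0.04$, by Markov's inequality, and the third fails with probability at most $0.1$. In the variables $(x_j,|x_j\cdot y_j|)\in\R^{d+1}$, these two conditions are a Boolean combination of four halfspaces, so they define a class of VC dimension $O(d)$. By the Vapnik--Chervonenkis inequality, at least $m/2$ children satisfy them for every $w$ and $e$, except with probability $(Cm/d)^{Cd}\eee^{-cm}\le\eee^{-d}$.

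For (G3), the nonzero summands form a Poisson process with rotation-invariant intensity. Given their lengths, their directions are independent and uniform. The subgaussian bound in each direction of a net shows that, except with probability $\eee^{-d}$, the squared norm of the sum is at most $C$ times the sum of the squared lengths. Since $F(h)\le(\delta-h)_+$, the latter is at most $C\alpha d\delta^2$ by (G1).
\end{proof}

We call a rooted tree \emph{good} if $(i,s)$ is good whenever $\mathrm{depth}(i)\le3\ell$ and $s\le\ell$. This depends only on the vertices of depth at most $4\ell+1$. To model a short move of the root, let $|u^0|\le a\sqrt d$. The \emph{shifted descent} starts with the value $u^0$ at the root and $0$ elsewhere, and the root's projection ball is centered at $u^0$.

\begin{lemma}\label{lem:contract}
There is an absolute constant $c_1>0$ such that, on a good tree, the results $u,u'$ of $\ell$ steps of the descent and of any shifted descent satisfy
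\[
\sum_i|u_i-u_i'|^2\le(1-c_1)^{2\ell}a^2d .
\]
\end{lemma}

\begin{proof}
Every field in this proof satisfies $|u_i|\le3a\sqrt d$ for all $i$. Such a field is \emph{tame at $(i,s)$} if $|u_i|\le a\sqrt d$ and $|u_j-y_j^s|\le\delta/100$ for each child $j$ of $i$. This is a convex condition.

\emph{Step 1: convexity.} Let $u$ be tame at a good pair $(i,s)$. For each child $j$,
\[
|h_{ij}(u)-h_j|\le|x_j\cdot u_i|+|x_j\cdot y_j|+\delta/8,\qquad |x_{ij}(u)-x_j|\le1/(20\sqrt d).
\]
Call $j$ \emph{active} if $h_j\le|x_j\cdot u_i|+|x_j\cdot y_j|+2\delta$. For the other children, $F$ and $F'$ vanish at $h_{ij}(u)$. For a unit vector $e$, (G1) with $w=u_i$ and $w'=\delta\sqrt d\,e$ gives
\begin{equation}\label{eq:active}
\#\{\text{active } j\}\le C\alpha d,\qquad\sum_{j\text{ active}}(x_j\cdot e)^2\le C\alpha .
\end{equation}
Together with (G2), this yields
\[
\frac{\alpha}{4000}\le\sum_j|F'(h_{ij}(u))|\,(x_{ij}(u)\cdot e)^2\le C\alpha,\qquad\sum_j\frac{F(h_{ij}(u))}{d}\le C\alpha\delta .
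\]
Now let $W$ be a finite set of vertices such that $(i,s)$ is good and $u$ is tame at $(i,s)$ for all $i\in W$. Let $e=(e_i)$ be a field supported on $W$. On each edge of~\eqref{eq:hess}, with parent $i$, child $j$ and $x=x_{ij}(u)$, we use
\[
\tfrac12(x\cdot e_i)^2-2|e_j|^2\le\big(x\cdot(e_j-e_i)\big)^2\le2(x\cdot e_i)^2+4|e_j|^2 .
\]
Each vertex has only one parent, so the terms in $e_j$ add up to at most $C\|e\|^2$. Hence
\[
\big(\alpha/8000-C-C\alpha\delta\big)\|e\|^2\le Q_u(e)\le C\alpha\|e\|^2 .
\]
We can therefore take $\eta=c/\alpha$ so that $I-\eta\nabla^2U(u)$, restricted to $W$, has norm at most $1-c_1$. The same bound holds for the energy of any subtree $T_j$.

Write $\Theta(u)=u-\eta\nabla U(u)$. Suppose $u$ and $u'$ are both tame on $W$, and $W'\subseteq W$ has all its neighbors in $W$. Integrating along the segment from $u$ to $u'$ gives
\begin{equation}\label{eq:contract}
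\|\Theta(u)-\Theta(u')\|_{W'}\le(1-c_1)\,\|u-u'\|_W ,
\end{equation}
where $\|\cdot\|_W$ is the Euclidean norm of the restriction to $W$.

\emph{Step 2: tameness.} By a \emph{run} we mean a shifted descent on the whole tree, or the descent on some $T_j$. We claim that if $s\le\ell$ and $\mathrm{depth}(i)+2s\le3\ell$, then every run containing $i$ is tame at $(i,s)$ after $s$ steps, and its projection at $i$ has not acted. This is clear for $s=0$. Let $s\ge1$, assume the claim for earlier times, and let $u$ be a run containing $i$.

Take a child $j$ of $i$, and compare $u$ with the descent $u'$ on $T_j$. On $T_j$ they start equal and obey the same recursion, except for the force on $j$ from $i$, which has norm at most $3\delta$. Let $W_t$ be the set of vertices of $T_j$ within distance $s-t$ of $j$. For $t<s$, the vertices of $W_t$ satisfy $\mathrm{depth}+2t\le3\ell$, so both runs are tame there at time $t$. Since $\Pi$ is $1$-Lipschitz, \eqref{eq:contract} shows that the distance $\Delta_t$ between the runs on $W_t$ at time $t$ obeys $\Delta_{t+1}\le(1-c_1)\Delta_t+3\eta\delta$. So at time $s$,
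\begin{equation}\label{eq:cavity}
|u_j-y_j^s|\le3\eta\delta/c_1\le C\delta/\alpha\le\delta/100 .
\end{equation}

It remains to bound $u_i$. Let $u$ now denote the field at time $s-1$, and let $u^\circ$ be $u$ with $u_i$ replaced by $0$. Both are tame at $(i,s-1)$, so Step 1 with $W=\{i\}$ gives
\[
|\Theta(u)_i|\le(1-c_1)\,a\sqrt d+\eta\,|\nabla_iU(u^\circ)| .
\]
The vector $\nabla_iU(u^\circ)$ differs from the sum in (G3) for $(i,s-1)$ in three ways. The parent of $i$ contributes at most $3\delta$. Replacing $x_j$ by $x_j+u_j/d$ contributes at most $C\alpha\delta\,a\sqrt d$. Finally, by~\eqref{eq:cavity} at time $s-1$, replacing $y_j$ by $u_j$ changes each force by at most $C\delta/\alpha$, and only for children that are active for $u^\circ$. By~\eqref{eq:active} and Cauchy--Schwarz, this contributes at most $C\delta\sqrt d$. As $\delta=1000a$, we obtain
\[
\eta\,|\nabla_iU(u^\circ)|\le C(\alpha^{-1/2}+\delta)\,a\sqrt d\le c_1a\sqrt d .
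\]
Thus $|\Theta(u)_i|\le a\sqrt d$. This point lies in the projection ball, shifted or not, and the claim follows.

\emph{Step 3: contraction.} Up to time $\ell$, the descent and the shifted descent agree at all depths greater than $\ell$. By Step 2 we may apply~\eqref{eq:contract} at times $0,\dots,\ell-1$, with $W'$ and $W$ the vertices of depth at most $\ell$ and $\ell+1$. The initial distance is at most $a\sqrt d$.
\end{proof}

\subsection{Modulated Configurations}\label{sec:mod}

The next definitions apply to any set $X$ of at most $n$ centers. Let $N(y;X)$ be the number of centers in $B(y,1)$. The \emph{free set} $\Free(X)=\{y:N(y;X)=0\}$ consists of the positions where another sphere fits. With the convention $0^0=1$, put
\[
p_z(X)=\frac1V\int_\T z^{N(y;X)}\dd y\quad(0\le z\le 1),\qquad p(X)=p_0(X)=\frac{|\Free(X)|}V .
\]
Let $r_j=R\,\eee^{-\gamma j}$, let $j_*$ be the first index with $r_{j_*}\le r_*$, and put $\varepsilon=r_{j_*}^d$. Then $j_*\le d$ and $d^{-d}\le\varepsilon\le\eee^{-40K}$.

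A \emph{test} is a pair $\omega=(g,z)$, where $z\in[0,1]$ and $g$ is a measurable $[0,1]$-valued function that vanishes outside $B(0,R)$. Its value at the location $x$, and a regularized version of that value, are
\[
I_\omega(x;X)=\frac1v\int g(y-x)\,z^{N(y;X)}\dd y,\qquad
G_\omega(x;X)=\max_{J\subseteq X}\ \eee^{-|J|/b^{16}}\big(\varepsilon+I_\omega(x;X\setminus J)\big).
\]
Because of the maximum over $J$, deleting one center raises $\log G_\omega$ by an amount between $0$ and $b^{-16}$, for every $X$. Also $\varepsilon\le G_\omega\le2\eee^{\sqrt d}$. So $\log G_\omega$ ranges over an interval of length at most $d^2$, and a maximizing $J$ has $|J|\le b^{17}$.

We use two kinds of tests. The \emph{ball tests} have $g=\one_{B(0,r)}$ with $r\in\{1,r_0,\dots,r_{j_*}\}$, and $z$ a multiple of $1/\lceil22K\rceil$. There are at most $d^3$ of them.

The other tests come from \emph{probes}. A probe assigns, measurably, to each $\xi\in\T$ and each tuple $\mathbf w$ of between $1$ and $k$ points, a center $x\in\T$ and a $[0,1]$-valued function $g$ that vanishes outside $B(x,R)$. We require that translating $\mathbf w$ translates $x$ and $g$. The associated test is $(g(x+\cdot),0)$. In Section~\ref{sec:nbhd} we will list $2k+1$ probes. They depend only on $d$, $n$ and $L$, and until then it does not matter what they are. A \emph{random probe test} is obtained by choosing the probe, the length of $\mathbf w$, and $\mathbf w$ itself uniformly, and taking $\xi\sim\nu$. By translation invariance, the center $x$ is then uniform and independent of the test.

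Let $\pi$ be the equal mixture of a uniformly random ball test, a random probe test, and a special symbol $*$. Let $\lambda$ be the law of $(\omega,x,x')$, where $\omega\sim\pi$ and $x,x'$ are independent uniform points of $\T$. We define a score by
\[
f_X(\omega,x,x')=\log\frac{G_\omega(x;X)}{G_\omega(x';X)},\qquad
f_X(*,x,x')=4d^2\log\Big(1+\frac{|X\cap B(x,R)|}{b^8}\Big).
\]
The symbol $*$ detects overcrowded regions. Finally, we set
\[
\Psi(X)=b^{-2}\log\int\eee^{b^2f_X}\dd\lambda,\qquad q_X=\eee^{b^2(f_X-\Psi(X))},\qquad\Phi(X)=\sqrt{q_X}\in L^2(\lambda).
\]
Thus $\Psi$ is a soft maximum of the score, and the probability density $q_X$ records where that maximum is attained. The modulated configurations are
\[
\Mod=\{X\in\Omega:\Psi(X)\ge1/b\}.
\]
We will often use that \emph{adding or deleting one center changes $f_X$, and hence $\Psi(X)$, by at most $b^{-7}$}.

\begin{lemma}\label{lem:slow}
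We have $\Exp(\Psi(X_1)-\Psi(X_0))^2\le b^{-7}/n$ and $\Exp\|\Phi(X_1)-\Phi(X_0)\|^2\le2b^{-3}/n$.
\end{lemma}

\begin{proof}
Write $X=X_0$ and $X'=X_1$, with densities $q$ and $q'$, and let $\Delta$ denote the change from $X$ to $X'$. Put $\mathcal E=\int(q+q')(\Delta f)^2\dd\lambda$. By convexity, $\Delta\Psi$ lies between $\int q\,\Delta f\dd\lambda$ and $\int q'\Delta f\dd\lambda$, so $(\Delta\Psi)^2\le\mathcal E$. Also
\[
\|\Delta\Phi\|^2\le\frac{b^4}{4}\int(q+q')(\Delta f-\Delta\Psi)^2\dd\lambda\le2b^4\mathcal E .
\]
It therefore suffices to show that $\Exp\,\mathcal E\le b^{-7}/n$.

For $\omega\neq*$, we bound $(\Delta f)^2$ by twice the sum of the squared changes of $\log G_\omega(x)$ and $\log G_\omega(x')$. The pair $(X,X')$ is exchangeable, and $q'\le2q$. So, at the cost of a constant factor, we may use the weight $q$ and count only the \emph{decreases} of these two quantities and of $f(*,x,x')$. We now condition on $X$.

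If $B(x,R)$ contains $m$ centers, then $f(*,x,x')$ decreases with probability at most $m/n$, and by at most $4d^2/(b^8+m-1)$. The expected squared decrease is at most $Cd^4b^{-8}/n$.

Next fix a test $\omega=(g,z)$ and a point $x$, and let $J$ attain the maximum in $G_\omega(x;X)$. Let $\sigma$ be the measure with density
\[
\frac{g(y-x)\,z^{N(y;X\setminus J)}}{v\,(\varepsilon+I_\omega(x;X\setminus J))}.
\]
Its mass is at most $1$. If $x_i$ moves to $x_i+\xi$, then deleting $J\setminus\{x_i\}$ from $X'$ shows that
\[
G_\omega(x;X')\ge\big(1-\sigma(B(x_i+\xi,1))\big)\,G_\omega(x;X).
\]
The decrease of $\log G_\omega(x)$ is also at most $b^{-16}$, so its square is at most $2b^{-16}\sigma(B(x_i+\xi,1))$. Averaging over $i$ and $\xi$,
\[
\Exp\,\sigma(B(x_i+\xi,1))=\frac1n\int\Exp\,N(y-\xi;X)\dd\sigma(y)\le\frac1n\max_yN(y;X).
\]
If $\max_yN(y;X)\le b^8$, the expected squared decrease is thus at most $2b^{-8}/n$. Otherwise $f_X(*,x,x')\ge4d^2\log2$ for all $x$ in some ball of radius $d^{-1/2}$, which fills at least a fraction $\eee^{-d^2}$ of $\T$. All scores with $\omega\neq*$ are at most $d^2$, so $q$ gives $\{\omega\ne*\}$ mass at most $\eee^{-b^2}\le1/n$. Their contribution is then at most $Cb^{-32}/n$. Adding these bounds proves the lemma.
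\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}(a)]
For $X\in\Omega$, let $\mathcal A_X=\{Y\in\Omega:\|\Phi(Y)-\Phi(X)\|\le b^{-1/2}\}$. This event ignores labels. Since $t\le nb$, Lemmas~\ref{lem:type} and~\ref{lem:slow} give $\Prob[X_t\notin\mathcal A_{X_0}]\le2/b$. It remains to show that $\mu(\mathcal A_X)=o(1)$ for each $X\in\Mod$.

Translations act on $L^2(\lambda)$ by a strongly continuous group of unitary maps $\tau_s$, with $\Phi(X+s)=\tau_s\Phi(X)$. We first show that some translation moves $\Phi(X)$ by at least $1/3$. Since $\Psi(X)\ge1/b$, the event $\{f_X\le1/(2b)\}$ has $q_X$-probability at most $\eee^{-b/2}$. Let $\theta_\omega$ be its conditional probability given $\omega$.

For a test $\omega$, let $m$ be a median of $G_\omega(\cdot\,;X)$ under the uniform measure. Consider the events $\{G_\omega(x;X)>m\}$ and $\{G_\omega(x';X)<m\}$. Under $q_X$ they are independent given $\omega$, and if both fail then $f_X\le0$. So one of them, which we call $E_\omega$, fails with conditional probability at most $\sqrt{\theta_\omega}$. For $\omega=*$ we take $E_*=\{f_X>1/(2b)\}$. Together these sets form an event $E$ with $q_X(E)\ge1-\eee^{-b/4}$.

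Each $E_\omega$ confines one of $x,x'$ to a set that fills at most half of $\T$. For $E_*$ this follows from Markov's inequality, since $|X\cap B(x,R)|$ has mean $KR^d$. Hence the average of $q_{X+s}(E)$ over $s$ is at most $1/2$. As $|q_X(E)-q_{X+s}(E)|\le\|\Phi(X)-\Phi(X+s)\|$, some $s$ has $\|\tau_s\Phi(X)-\Phi(X)\|\ge1/3$.

Now let $H=\{s:\|\tau_s\Phi(X)-\Phi(X)\|\le2b^{-1/2}\}$ and $j=\lfloor\sqrt b/7\rfloor$. By the triangle inequality, the $j$-fold sumset of $H$ is a proper compact subset of $\T$. The Macbeath--Kneser inequality~\cite{kneser} states that nonempty compact sets $A,B\subseteq\T$ satisfy $|A+B|\ge\min(V,|A|+|B|)$. It follows that $|H|<V/j$. For any $Y$, the set of $s$ with $Y+s\in\mathcal A_X$ lies in a translate of $H$. Since $\mu$ is translation invariant, $\mu(\mathcal A_X)\le1/j$.
\end{proof}

\subsection{The Free Volume of a Homogeneous Configuration}\label{sec:free}

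We call a set $X$ of at most $n$ centers \emph{homogeneous} if $\Psi(X)\le3/b$. A test and a location $(\omega,x)$ form an \emph{$m$-regular} pair for $X$ if $|f_X(\omega,x,x')|\le m/b$ for all but a fraction $b^{-2}$ of the points $x'$. If $X$ is homogeneous, then $\lambda\{f_X>4/b\}\le\eee^{-b}$. The score of a test is antisymmetric in $x$ and $x'$, so
\begin{equation}\label{eq:irregular}
\lambda\{\omega\neq*\text{ and }(\omega,x)\text{ is not $4$-regular for }X\}\le2b^2\eee^{-b}\le\eee^{-b/2}.
\end{equation}

Put $R_-=(1-r_*^2/2)^{1/2}$. A point $x$ is \emph{clear} for the test $(g,z)$ if $g(\cdot-x)$ vanishes on $B(x_i,1)$ for every center $x_i\in B(x,R_-)$. All but a fraction $KR_-^d\le b^{-2}$ of the points have no such center, and so are clear for every test.

\begin{lemma}\label{lem:free}
Let $X$ be homogeneous, and write $p=p(X)$.
\begin{itemize}
\item[(i)] $p\ge\eee^{-17K}$.
\item[(ii)] $|\Free(X)\cap B(x,R)|\le20\,\eee^{\sqrt d}\,pv$ for every $x$.
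\item[(iii)] If $\omega=(g,0)$, the pair $(\omega,x)$ is $5$-regular, and $x$ is clear for $\omega$, then
\[
\Big|\int_{\Free(X)}g(y-x)\dd y-p\int g\,\Big|\le b^{-3/4}\,pv .
\]
\end{itemize}
\end{lemma}

\begin{proof}
We start with a geometric fact. If $r_*\le r\le R$ and $|x_i-x|\ge R_-$, then the lens $B(x,r)\cap B(x_i,1)$ lies in a ball of radius $r\eee^{-\gamma}$. Indeed, take $s=r_*^2/4$ and $o=(1-s)x+sx_i$. For $y$ in the lens,
\begin{align*}
|y-o|^2&=(1-s)|y-x|^2+s|y-x_i|^2-s(1-s)|x-x_i|^2\\
&< r^2-\frac{sr_*^2}2+s^2=r^2-\frac{r_*^4}{16}\le r^2\eee^{-2\gamma}.
\end{align*}

Fix one of the values of $z$ used in the ball tests. Let $M(r)=\sup_xG_\omega(x;X)$, where $\omega$ is the ball test of radius $r$. Suppose now that $\omega=(g,z)$ is any test that vanishes outside $B(0,r_j)$, with $j<j_*$, and that $x$ is clear for it. We claim that
\begin{equation}\label{eq:GI}
I_\omega(x;X)\le G_\omega(x;X)\le\varepsilon+I_\omega(x;X)+b^{17}M(r_{j+1}).
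\end{equation}
To see this, let $J$ be a maximizer. Deleting $J$ changes the integrand of $I_\omega$ only on at most $b^{17}$ lenses, each contained in a ball of radius $r_{j+1}$. The integral of $\eee^{-|J|/b^{16}}z^{N(y;X\setminus J)}/v$ over such a ball is at most $M(r_{j+1})$, by the definition of $G$.

Next we compare the supremum of a ball test $\omega$, of radius $r$, with a typical value. Moving $x$ by at most $\eee^{-d^2}$ changes each $I_\omega(x;X\setminus J)$ by at most $\varepsilon$, and so changes $G_\omega(x;X)$ by a factor of at most $2$. A ball of that radius fills at least a fraction $\eee^{-2d^3}$ of $\T$. By~\eqref{eq:irregular}, it contains a point that forms a $4$-regular pair with $\omega$. Hence $M(r)\le3G_\omega(x';X)$ for all but a fraction $b^{-2}$ of the points $x'$. The mean of $I_\omega(\cdot\,;X)$ is $p_zr^d$, so we can choose such an $x'$ that is clear and has $I_\omega(x';X)\le3p_zr^d$. By~\eqref{eq:GI},
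\begin{equation}\label{eq:recursion}
M(r)\le3\varepsilon+9p_zr^d+3b^{17}M(r_{j+1})\qquad\text{if } r\le r_j\text{ and }j<j_* .
\end{equation}
We have $M(r_{j_*})\le2\varepsilon$ and $r_{j+1}^d=b^{-40}r_j^d$. Downward induction on $j$ therefore gives
\[
M(r_j)\le10\big(p_zr_j^d+(\varepsilon r_j^d)^{1/2}\big).
\]
In particular, using~\eqref{eq:recursion} once more for $r=1$,
\begin{equation}\label{eq:three}
M(R)\le10\,\eee^{\sqrt d}(p_z+\sqrt\varepsilon),\qquad M(r_1)\le b^{-19}(p_z+\sqrt\varepsilon),\qquad M(1)\le10(p_z+\sqrt\varepsilon).
\end{equation}

For (i), the last of these bounds shows that at each of our values $z>0$,
\[
\frac{\mathrm dp_z}{\mathrm dz}=\frac1V\sum_i\int_{B(x_i,1)}z^{N(y;X\setminus x_i)}\dd y\le K\,\eee^{1/b^{16}}M(1)\le11K(p_z+\sqrt\varepsilon).
\]
Since $p_z$ is convex in $z$, lowering $z$ by $1/\lceil22K\rceil$ at most halves $p_z+\sqrt\varepsilon$. Starting from $p_1=1$, we get $p+\sqrt\varepsilon\ge2^{-\lceil22K\rceil}\ge\eee^{-16K}$. As $\sqrt\varepsilon\le\eee^{-20K}$, this proves (i). It also shows that $\sqrt\varepsilon\le p$ and $\varepsilon\le b^{-2}p$. Part (ii) is now the first bound in~\eqref{eq:three} with $z=0$.

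For (iii), \eqref{eq:GI} and~\eqref{eq:three} give $0\le G_\omega-I_\omega\le3b^{-2}p$ at clear points. Moreover $I_\omega\le G_\omega\le M(R)\le20\,\eee^{\sqrt d}p$ everywhere. So for all but a fraction $2b^{-2}$ of the points $x'$,
\[
|I_\omega(x;X)-I_\omega(x';X)|\le5M(R)/b+3b^{-2}p ,
\]
and for the others the difference is at most $M(R)$. We average over $x'$ and use that $I_\omega(\cdot\,;X)$ has mean $(p/v)\int g$.
\end{proof}

\subsection{The Neighborhood of a Typical Sphere}\label{sec:nbhd}

In this subsection $X\sim\mu$ and $\xi\sim\nu$ are independent, and $X^-=X\setminus x_n$. Besides symmetry in the labels, we use one property of $\mu$: given some of the centers, the others are uniform among their legal positions. We restrict attention to unmodulated configurations through the cutoff
\[
\chi(X)=\min\big\{1,\,(2-b\Psi(X))_+\big\}.
\]
It equals $1$ outside $\Mod$, and it changes by at most $b^{-6}$ when a center is added or deleted. If $\chi(X)>0$, then $X$ stays homogeneous under up to $b$ such changes.

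\begin{lemma}\label{lem:degree}
With probability at least $1-n^{-3}$, either $\chi(X)=0$ or all degrees of $\Gamma(X)$ are less than $D$.
\end{lemma}

\begin{proof}
Let $A_j$ be the event that $x_2,\dots,x_{j+1}\in B(x_1,R)$ and $\Psi(X)\le2/b+2(D-j)b^{-7}$. Condition on all centers except $x_{j+1}$. If $A_j$ is still possible, then these centers form a homogeneous set, and $A_{j-1}$ holds wherever $x_{j+1}$ is placed. By Lemma~\ref{lem:free}(ii), $\Prob[A_j]\le(20\,\eee^{\sqrt d}v/V)\,\Prob[A_{j-1}]$. So the failure probability is at most $n\binom nD(20\,\eee^{\sqrt d}v/V)^D\le n\eee^{-D}\le n^{-3}$.
\end{proof}

The next lemma is an approximate form of Mecke's identity, which characterizes the Poisson process. A \emph{rule} assigns a function $g_Y$ to $\xi$ and to each set $Y$ of centers with a distinguished center $x_1$. We require that $g_Y$ is either zero, or the function produced by one of our probes from $\xi$ and a tuple of distinct centers of $Y$. In the latter case, the probe's center must be clear in $Y$ for the associated test.

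\begin{lemma}\label{lem:mecke}
For every measurable rule,
\[
\bigg|\,\Exp\Big[\chi(X)\Big(\sum_{i\ge2}g_{X\setminus x_i}(x_i)-\frac nV\int g_{X^-}\Big)\Big]\bigg|\le b^{-1/2}.
\]
\end{lemma}

\begin{proof}
We first show that the following holds except with probability $\eee^{-b/4}$: if $\chi(X^-)>0$, then every probe, applied to $\xi$ and any tuple of distinct centers of $X^-$, yields a test and a center that form a $5$-regular pair for $X^-$.

Fix the probe and the labels of a tuple $\mathbf w$ of length $m\le k$, and condition on $Y=X^-\setminus\mathbf w$. If $\chi(X^-)>0$ is still possible, then $Y$ and all its extensions by at most $m+1$ centers are homogeneous. By Lemma~\ref{lem:free}(i), the legal values of $(\mathbf w,x_n)$ have volume at least $(\eee^{-17K}V)^{m+1}$. So the law of $\mathbf w$ is at most $\eee^{17K(k+1)}$ times the uniform law. For uniform $\mathbf w$ and $\xi\sim\nu$, \eqref{eq:irregular} shows that the pair fails to be $4$-regular for $Y$ with probability at most $3k(2k+1)\eee^{-b/2}$. A pair that is $4$-regular for $Y$ is $5$-regular for $X^-$. There are at most $(2k+1)kn^k$ choices of probe and labels. Since $k\le b^{1/100}$ and $n\le\eee^{d^2}$, a union bound proves the claim.

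By symmetry, the sum in the lemma contributes $(n-1)\,\Exp[\chi(X)g_{X^-}(x_n)]$. In both terms we may replace $\chi(X)$ by $\chi(X^-)$. The two agree unless $X^-$ is homogeneous, so by Lemma~\ref{lem:free}(ii) the error is at most $Cb^{-6}K\eee^{\sqrt d}$. Given $X^-$ and $\xi$, the center $x_n$ is uniform on $\Free(X^-)$. When $\chi(X^-)>0$, and outside the exceptional event above, Lemma~\ref{lem:free}(iii) gives
\[
\Big|(n-1)\,\Exp\big[g_{X^-}(x_n)\mid X^-,\xi\big]-\frac nV\int g_{X^-}\Big|\le Kb^{-3/4}+\frac{K\eee^{\sqrt d}}n .
\]
The exceptional event contributes at most $2n\eee^{-b/4}$.
\end{proof}

We apply the identity twice. The first application disposes of long steps.

\begin{lemma}\label{lem:long}
Let $\mathcal L$ be the event that $|\xi|>a/\sqrt d$ and the move from $x_1$ to $x_1+\xi$ is accepted. Then $\Exp[\chi(X)\one_{\mathcal L}]\le b^{-1/3}$.
\end{lemma}

\begin{proof}
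Our first probe takes $x_1$ to be the first entry of its tuple. Its center is $x=x_1+\xi$, and its function is the indicator of the crescent
\[
S=B(x,1)\setminus\big(B(x_1,1)\cup B(x,R_-)\big).
\]
The set $B(x,1)\setminus B(x_1,1)$ has the same volume as the central slab of width $|\xi|$ in a unit ball. So if $|\xi|>a/\sqrt d$, then $(n/V)|S|\ge K(ca-R_-^d)\ge2d$, because $Ka=\alpha d/1000$ and $\alpha$ is large.

Let $E_j$ be the event that $|\xi|>a/\sqrt d$, that no center other than $x_1$ lies in $B(x,R_-)$, and that exactly $j$ centers lie in $S$. Then $\mathcal L\subseteq E_0$. Put $\theta_j=\Exp[\chi(X)\one_{E_j}]$.

Let $g_Y=\one_S$ if $Y$ satisfies $E_j$, and $g_Y=0$ otherwise. This is a rule, and the sum in Lemma~\ref{lem:mecke} equals $(j+1)\one_{E_{j+1}}$. If $X$ satisfies $E_j$ and $x_n\notin S$, then $X^-$ satisfies $E_j$ too. By symmetry in the labels,
\[
(j+1)\,\theta_{j+1}\ge2d\Big(1-\frac j{n-1}\Big)\theta_j-b^{-1/2}.
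\]
For $j<d$ this gives $\theta_j\le\frac23\theta_{j+1}+b^{-1/2}$. Hence $\theta_0\le(2/3)^d+3b^{-1/2}$.
\end{proof}

The second application finds the tree. Let $\Good$ be the event that the vertices within distance $4\ell+1$ of $x_1$ in $\Gamma(X)$ induce a tree, and that this tree is good in the sense of Section~\ref{sec:tree}.

\begin{lemma}\label{lem:tree}
We have $\Exp[\chi(X)\one_{\Good^c}]\le b^{-1/3}$.
\end{lemma}

\begin{proof}
Explore $\Gamma(X)$ by breadth-first search from $o_1=x_1$. Step $s$ takes the next vertex $o_s$ in the queue and reveals the set $\zeta_s$ of centers in
\[
S_s=B(o_s,R)\setminus\Big(B(o_s,1)\cup\bigcup_{t<s}B(o_t,R)\Big).
\]
These centers join the queue in the lexicographic order of their positions relative to $o_s$. We process only vertices of depth at most $4\ell$, and we run for $k$ steps, taking $S_s=\emptyset$ once the search has finished. If all degrees are less than $D$, the search finishes and finds at most $k$ centers. Let $\Good'\subseteq\Good$ be the event that it finishes and that the centers found induce a good tree.

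In the \emph{ideal search}, each $\zeta_s$ is instead a fresh Poisson process of intensity $n/V$ on $S_s$. We couple it with the Poisson tree, laid out in $\T$. Except with probability $k\eee^{-D}$, that tree has at most $k$ vertices of depth at most $4\ell+1$. If $|o-o'|\ge1$, then a given child of $o$ lands in $B(o',R)$ with probability at most
\[
\frac{(R^2-1/4)^{d/2}}{R^d-1}\le0.9^d .
\]
So, except with a further probability $k^2\,0.9^d$, no vertex lands within distance $R$ of an earlier vertex other than its parent. The ideal search then coincides with the tree and finds no other edges. By Lemma~\ref{lem:good} and a union bound, the ideal search satisfies $\Good'$ with probability at least $1-1/b$.

We now exchange the ideal steps for the true ones, one at a time. Let $H_s(\zeta)$ be the probability of $\Good'$ when the first $s-1$ steps are the true ones, step $s$ reveals $\zeta$, and the later steps are ideal. Let $\bar H_s$ be its mean when $\zeta$ is Poisson on $S_s$. Then
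\begin{equation}\label{eq:telescope}
\one_{\Good'}-\Prob_{\mathrm{ideal}}[\Good']=\sum_{s=1}^k\big(H_s(\zeta_s)-\bar H_s\big).
\end{equation}
We rewrite each term by Stein's method~\cite{BB}. Let $\mathcal T_t$ be the semigroup of the process in which points are born in $S_s$ with intensity $n/V$ and die at rate $1$. For $y\in S_s$, put
\[
\psi_s(\zeta,y)=\int_0^\infty\big(\mathcal T_tH_s(\zeta\cup y)-\mathcal T_tH_s(\zeta)\big)\dd t ,
\]
and let $\psi_s(\zeta,y)=0$ for $y\notin S_s$. The extra point survives to time $t$ with probability $\eee^{-t}$, so $|\psi_s|\le1$. Integrating the equation for $\frac{\mathrm d}{\mathrm dt}\mathcal T_tH_s$ over $t$ gives
\begin{equation}\label{eq:stein}
H_s(\zeta)-\bar H_s=\sum_{y\in\zeta}\psi_s(\zeta\setminus y,y)-\frac nV\int\psi_s(\zeta,y)\dd y .
\end{equation}

Our remaining $2k$ probes are as follows. For $s\le k$, run $s$ steps of the search on the points of the tuple $\mathbf w$, starting from its first entry. Output the center $o_s$, and either the positive or the negative part of $\psi_s(\zeta_s,\cdot)$. (If the search has already finished, output the first entry and the zero function.) These probes do not depend on $\Psi$, so our definitions are not circular.

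For each of them, let $g_Y$ be its output on the centers found by the first $s$ steps of the search in $Y$, or zero if there are more than $k$ such centers. This is a rule: the only center within distance $R_-$ of $o_s$ is $o_s$ itself, and $B(o_s,1)$ misses $S_s$.

Suppose that all degrees of $\Gamma(X)$ are less than $D$. A center $x_i$ lies in the region $S_s$ computed from $X\setminus x_i$ exactly when it lies in the set $\zeta_s$ computed from $X$, and in that case the two searches agree before step $s$. So the sum in~\eqref{eq:stein}, at $\zeta=\zeta_s$, is the difference of the sums in Lemma~\ref{lem:mecke} for our two rules. The integrals match as well, unless $x_n$ is among the centers found, which has probability at most $k/(n-1)$. By Lemmas~\ref{lem:degree} and~\ref{lem:mecke},
\[
\big|\Exp\big[\chi(X)\big(H_s(\zeta_s)-\bar H_s\big)\big]\big|\le2b^{-1/2}+CkK\eee^{\sqrt d}/n+Cn^{-2}\le3b^{-1/2}.
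\]
Summing in~\eqref{eq:telescope} gives $\Exp[\chi(X)\one_{\Good^c}]\le1/b+3kb^{-1/2}\le b^{-1/3}$.
\end{proof}

\subsection{Persistence of the Cages}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}(b)]
For $x\in\T$, let $\beta_x$ be the function $y\mapsto(a/\sqrt d-|y-x|)_+$, normalized to be a unit vector in $L^2(\T)$. Its gradient has squared norm $(d+1)(d+2)d/(2a^2)$, so
\[
\|\beta_x-\beta_{x'}\|^2\le\min\big\{2,\ d^3|x-x'|^2/a^2\big\}.
\]
Also $\beta_x\perp\beta_{x'}$ when $|x-x'|\ge2a/\sqrt d$. We will apply Lemma~\ref{lem:type} to
\[
\Xi(X)=\frac{\chi(X)}{\sqrt n}\,\big(\beta_{Z_1(X)},\dots,\beta_{Z_n(X)}\big).
\]
Consider one step from $X\sim\mu$ to $X'$. By symmetry we may assume that it picks sphere $1$. With $\Sigma=\sum_i\|\beta_{Z_i(X')}-\beta_{Z_i(X)}\|^2$,
\[
\|\Xi(X')-\Xi(X)\|^2\le2\big(\chi(X')-\chi(X)\big)^2+\frac2n\min\{\chi(X),\chi(X')\}\,\Sigma .
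\]
The first term has mean at most $2b^{-5}/n$ by Lemma~\ref{lem:slow}. If the move is rejected, then $\Sigma=0$.

Suppose that $X\in\Good$ and that the move is accepted and has $|\xi|\le a/\sqrt d$. Two centers at distance at least $R$ exert no force on each other after displacements of at most $3a/\sqrt d$ each. So the descent on $\Gamma(X')$ produces the same positions as the shifted descent on $\Gamma(X)$ with $u^0=d\xi$. Only vertices within distance $\ell$ of $x_1$ feel the shift, and their cage centers can be computed inside the good tree. By Lemma~\ref{lem:contract},
\[
\sum_i|Z_i(X')-Z_i(X)|^2\le(1-c_1)^{2\ell}a^2/d,\qquad\text{so}\qquad\Sigma\le d^2(1-c_1)^{2\ell}.
\]

The remaining cases lie in $\Good^c\cup\mathcal L$. Here we use that $Z_i(X')=Z_i(X)$ unless $i$ is within distance $\ell$ of sphere $1$ in $\Gamma(X)$ or in $\Gamma(X')$. If both graphs have all degrees less than $D$, then $\Sigma\le4k$. Lemma~\ref{lem:degree} applies to both $X$ and $X'$. Together with Lemmas~\ref{lem:long} and~\ref{lem:tree}, it gives
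\[
n\,\Exp\|\Xi(X')-\Xi(X)\|^2\le2b^{-5}+2d^2(1-c_1)^{2\ell}+16k\,b^{-1/3}+8n^{-2}\le\eee^{-c_1\ell}.
\]

Since $\ell\ge c\,\eee^{-160\varphi}\sqrt d$ and $C_0$ is large, our assumption on $t$ implies $t\le n\eee^{c_1\ell/2}$. By Lemma~\ref{lem:type},
\[
\Exp\|\Xi(X_t)-\Xi(X_0)\|^2\le\eee^{-c_1\ell/2}.
\]
If $X_0\notin\Mod$, then $\chi(X_0)=1$, and each $i$ with $|Z_i(X_t)-Z_i(X_0)|\ge2a/\sqrt d$ contributes at least $1/n$ to this squared norm. By~\eqref{eq:close} and symmetry in the labels,
\[
\Prob\big[X_0\notin\Mod\text{ and }|x_1(t)-x_1(0)|\ge6a/\sqrt d\,\big]\le\eee^{-c_1\ell/2}=o(1).
\]
Finally, $6a\le\alpha/\varphi\le C_0/\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (a) of Theorem~\ref{thm:dichotomy} handles initial states in $\Mod$. For $X\notin\Mod$, let $\mathcal B_X$ be the set of configurations in which at least half of the centers lie within distance $1/2$ of some center of $X$. This event ignores labels. By part (b) and Markov's inequality, $\Prob[X_0\notin\Mod\text{ and }X_t\notin\mathcal B_{X_0}]=o(1)$. On the other hand, each center is uniform on $\T$ under $\mu$, so $\mu(\mathcal B_X)\le2K2^{-d}=o(1)$.
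\end{proof}

\section{Further Improvement}

Our constant $C_0$ is far larger than the predicted $4.8$. The arguments that produce the Poisson tree do not depend on $\varphi$ being large in any essential way, so the main loss is in the analysis of the tree in Section~\ref{sec:tree}. The exponent $\sqrt d$ is presumably not optimal either. It comes from the degree $\eee^{\Theta(\sqrt d)}$ of $\Gamma(X)$, which limits the depth to which the tree can be followed.

We have proved only the slow half of the predicted transition. The other half would say that, when $\varphi$ is a small constant, local moves decorrelate in a number of sweeps polynomial in $d$ and $L$. The results of~\cite{GJMPPS} concern dynamics that insert and delete spheres, and do not give this. Conversely, our theorem does not apply to those dynamics, which are predicted to arrest only near density $\frac12\,d\log d\;2^{-d}$~\cite{IZ}.

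Finally, we do not know which alternative of Theorem~\ref{thm:dichotomy} is typical for large $\varphi$. We expect this to be tied to the open question of whether packings of density $(2-c)^{-d}$ exist.

\end{document}
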